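\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmapp}{Theorem~8.1}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\f}{{F_n}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand\pref[1]{(\ref{#1})}
\DeclareMathOperator{\area}{\mathsf{area}}

\title{Surface subgroups of doubles of free groups along finitely generated subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
H.~Wilton proved that a one-ended hyperbolic graph of free groups contains a surface subgroup, provided that its edge groups are cyclic. For doubles, we remove the restriction on the edge groups. If $K$ is any finitely generated subgroup of $\f$, then either:
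\begin{enumerate}
\item $K$ is a free factor, and $\f*_K\f$ is free; or
\item $\f*_K\f$ contains the fundamental group of a closed aspherical surface.
\end{enumerate}
More generally, we answer Gromov's surface subgroup question for all doubles of virtually free groups along finitely many finitely generated subgroups.

The surface is found by an algorithm. As an application, free factors are detected by the rational homology of finite covers.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

Let $G$ be a group and let $\vec K=(K_1,\dots,K_N)$, $N\ge1$, be a sequence of finitely generated subgroups. The {\it double} $D(G,\vec K)$ is the fundamental group of the graph of groups in which two copies of $G$ are joined by $N$ edges, the $i^{th}$ edge group being $K_i$ with its inclusion at both ends. If $N=1$ this is $G*_{K_1}G$. When $G$ is the free group $\f$, we call $\vec K$ a {\it free factor system} if $\f=K_1'*\dots*K_N'*F'$ for some conjugates $K_i'$ of the $K_i$ and some subgroup $F'$. A {\it surface subgroup} is a subgroup isomorphic to the fundamental group of a closed orientable surface of positive genus. Here is our main result.

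\begin{theorem}\label{T1}
Let $G$ be a finitely generated virtually free group and let $\vec K$ be a finite sequence of finitely generated subgroups of $G$.
\begin{enumerate}
\item\label{item:vf} Either $D(G,\vec K)$ is virtually free or it has a surface subgroup.
\item\label{item:free} If $G=\f$, then $D(G,\vec K)$ has a surface subgroup if and only if $\vec K$ is not a free factor system.
\end{enumerate}
In particular, if $D(G,\vec K)$ is one-ended and hyperbolic then it has a surface subgroup of genus at least two.
\end{theorem}

Gromov asked whether every one-ended hyperbolic group has a surface subgroup; see \cite{questions}. Doubles of free groups have been a standard test case. When the $K_i$ are cyclic, Theorem~\ref{T1} is known. Calegari \cite{cal:homology} treated doubles with positive second Betti number, further cases are due to Gordon--Wilton \cite{gw}, Kim--Wilton \cite{kw} and Kim--Oum \cite{ko}, and Wilton \cite{wilton} answered the question for all graphs of virtually free groups with virtually cyclic edge groups.

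Much less was known for edge groups of higher rank. Calegari--Walker \cite{cw} and Calegari--Wilton \cite{cwilton} found surface subgroups when the edge maps are random. Wilton \cite{wilton:cubulated} showed that a one-ended cubulated hyperbolic group that is not a surface group has a non-free subgroup of infinite index, but this does not produce a surface. To our knowledge, Gromov's question was open for $\f*_K\f$ already when $K$ has rank two.

Theorem~\ref{T1} comes from a statement about the free group itself. An {\it essential surface for $\vec K$} consists of a compact connected surface $S$ with $\partial S\ne\emptyset$ and $\chi(S)\le0$, an embedding $\pi_1(S)\to\f$, and a $\pi_1(S)$-equivariant injection from the set of boundary components of the universal cover $\tilde S$ to $\bigsqcup_i\f/K_i$.

\begin{theorem}\label{T2}
Let $\vec K$ be a finite sequence of finitely generated subgroups of $\f$. Exactly one of the following holds:
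\begin{enumerate}
\item $\vec K$ is a free factor system;
\item there is an essential surface for $\vec K$.
\end{enumerate}
Moreover, given generators for the $K_i$, one can decide which holds and, in the second case, construct the surface.
\end{theorem}

Our starting point is an idea of Bestvina, Feighn and Handel \cite{bfh}, who build on Whitehead \cite{whitehead} and Gersten \cite{gersten}. To extend results on conjugacy classes of elements to subgroups, they replace the length of a circuit by the volume of a Stallings graph. They cut the Stallings graph into star-shaped pieces and observe that the number of pieces separated by a partition is still a submodular function of the partition.

We use this idea twice. In Sections~\ref{s:cuts} and~\ref{s:cycles}, submodularity in a rose of locally minimal volume produces a non-zero mod~$2$ cycle, in a finite cover of the Stallings graph, that vanishes in the corresponding cover of the rose. In Sections~\ref{s:bands} and~\ref{s:T2} we span such cycles by surfaces, and we minimize the ratio of $-\chi$ to the volume of the cycle. Cutting into pieces turns this into a finite linear program, and a minimizer is essential.

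The principle that an extremal surface exists by linear programming, and is injective because it cannot be compressed, is Calegari's \cite{cal:homology, cal:rational}. Wilton \cite{wilton} uses a different linear program. What is new here is the quantity being minimized. The volume of a mod~$2$ cycle makes sense although the boundary curves of the surface are not prescribed, and it is unchanged by compressions and by boundary compressions. For cyclic $K_i$ this gives a short new proof that essential surfaces exist.

\begin{remark}
We do not settle Gromov's question for arbitrary graphs of free groups. The boundary curves of our surface are an output of the construction. In a double the same surface can be used on both sides, but in a general amalgam there is no reason for the curves found on the two sides to agree.
\end{remark}

The last section contains an application. Puder and Parzanchevski \cite{pp} characterized free factors by the measures that word maps induce on symmetric groups. We obtain an infinitesimal characterization for unitary groups.

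\begin{thmapp}[in part]
Let $w_1,\dots,w_k$ be a basis of a non-trivial subgroup $K<\f$. Then $K$ is a free factor if and only if the word map $(w_1,\dots,w_k):U(d)^n\to U(d)^k$ is a submersion for every $d$.
\end{thmapp}

\section{Background}\label{s:background}

Trivial entries of $\vec K$ do not affect either alternative of Theorem~\ref{T2}, and they only add free factors to the double. If every entry is trivial, then $\vec K$ is a free factor system and $D(\f,\vec K)$ is free. So, when working in $\f$, we assume that each $K_i$ is non-trivial. Except in Section~\ref{s:application}, chains have coefficients in $\Z/2$ and are identified with sets of cells. Thus $+$ is symmetric difference.

A {\it marked rose} is a graph $R$ with one vertex, together with an identification of $\pi_1(R)$ with $\f$. Let $E$ be its set of $2n$ oriented edges, which we also regard as half-edges, and let $x\mapsto\bar x$ reverse orientation. The {\it Stallings graph} of $\vec K$ is the immersion $m:\Gamma\to R$, where $\Gamma$ is the disjoint union of the cores of the covers of $R$ corresponding to the $K_i$. It is finite, has no vertex of valence less than two, and can be computed by folding \cite{stallings}. Write $\Gamma_x=\Gamma_{\bar x}$ for the set of unoriented edges of $\Gamma$ over $x\in E$. The {\it volume} $\|\cdot\|$ of a finite graph, or of a $1$-chain, is its number of edges.

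Given a cover $R'\to R$, not necessarily connected, let $\Gamma'=R'\times_R\Gamma$ and let $m':\Gamma'\to R'$ be the projection. For a vertex $v$ and an edge $e$ of $R'$, let $\Gamma'_v$ and $\Gamma'_e$ be the sets of vertices over $v$ and of edges over $e$. Projection to $\Gamma$ identifies $\Gamma'_v$ with the vertex set of $\Gamma$, and $\Gamma'_e$ with $\Gamma_x$ if $e$ is labeled $x$. A half-edge $h$ of $e$ at $v$ gives an endpoint map
$$\iota_h:\Gamma'_e\to\Gamma'_v,$$
which is injective because $m'$ is an immersion.

Let $T$ be the universal cover of $R$, with base vertex $o$, and let $\Gamma_T=T\times_R\Gamma$. The components of $\Gamma_T$ are called {\it sheets}. As an $\f$-set, the set of sheets is $\bigsqcup_i\f/K_i$. Each sheet embeds in $T$ as a subtree without leaves. In particular, distinct edges of $\Gamma_T$ over one edge of $T$ lie in distinct sheets. Two sheets may have the same image in $T$; we still regard them as different.

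\begin{definition}\label{d:surface}
Let $R'\to R$ be a finite cover. A {\it surface over $R'$} is a compact surface $S$, possibly disconnected or non-orientable, with maps $f:S\to R'$ and $b:\partial S\to\Gamma'$ such that $m'\circ b=f|\partial S$. The mod~$2$ cycle in $\Gamma'$ represented by $b$ is denoted $[\partial S]$. We put
$$\chi^-(S)=\sum_j\max\{0,-\chi(S_j)\},$$
where the $S_j$ are the components of $S$.

We say that $S$ is {\it essential} if it is connected, $\partial S\ne\emptyset$, $\chi(S)\le0$, the map $f$ is $\pi_1$-injective, and a lift $(\tilde S,\partial\tilde S)\to(T,\Gamma_T)$ of $(f,b)$ sends distinct boundary components to distinct sheets. Such an $S$ is an essential surface for $\vec K$ in the sense of the introduction.
\end{definition}

\section{Volume and Cuts}\label{s:cuts}

As in \cite[Section~5]{bfh}, cut $\Gamma$ at the midpoints of its edges. The resulting {\it pieces} correspond to the vertices of $\Gamma$. The ends of a piece $Y$ are labeled by a set $\partial Y\subset E$ with at least two elements. For $A\subset E$, let $|A|$ be the number of pieces $Y$ such that $\partial Y$ meets both $A$ and $E-A$. For $x\in E$ we abbreviate $|\{x\}|$ to $|x|$. This is the cardinality of $\Gamma_x$, so $|x|=|\bar x|$.

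\begin{definition}
The marked rose $R$ is {\it minimal} if $|A|\ge|x|$ whenever $x\in A\subset E$ and $\bar x\notin A$.
\end{definition}

\begin{lemma}[\cite{gersten}, {\cite[Section~5]{bfh}}]\label{l:minimal}
A minimal rose exists and can be computed.
\end{lemma}

\begin{proof}
Suppose that $x\in A$, $\bar x\notin A$ and $|A|<|x|$. Blow up the vertex of $R$ to an edge separating $A$ from $E-A$, and then collapse $x$. This is a Whitehead move. In the Stallings graph, the blow-up inserts one edge in each of the $|A|$ separated pieces, and the collapse removes the $|x|$ edges over $x$. So the volume decreases, and this can happen only finitely often.
\end{proof}

From now on $R$ is minimal. The purpose of this section is to extend the inequality $|A|\ge|x|$ from partitions at one vertex to arbitrary partitions of the space of ends $\partial T$.

A {\it cut} is a clopen subset $U\subset\partial T$. A finite subtree $L\ni o$ {\it supports} $U$ if membership in $U$ of a ray from $o$ depends only on the first edge of the ray outside $L$. By compactness, every cut is supported by some $L$. A sheet $\Lambda$ is {\it split} by $U$ if $\partial\Lambda$ meets both $U$ and its complement. Such a sheet meets $L$, so the number $c(U)$ of split sheets is finite.

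For a vertex $u$ of $T$ and $A\subset E$, let $U_u(A)$ be the set of ends of rays from $u$ whose first edge has label in $A$. A sheet that misses $u$ is not split by $U_u(A)$, and the sheets through $u$ correspond to the pieces. Since sheets have no leaves,
\begin{equation}\label{e:local}
c\big(U_u(A)\big)=|A|.
\end{equation}

\begin{lemma}[cf.\ {\cite[Section~6.2]{bfh}}]\label{l:submodular}
For all cuts $U$ and $V$,
$$c(U\cap V)+c(U\cup V)\le c(U)+c(V).$$
\end{lemma}

\begin{proof}
Compare the contributions of one sheet $\Lambda$. If it is split by both $U$ and $V$, it contributes $2$ on the right. If it is split by neither, it contributes $0$ on the left. If it is split by $U$ only, then $\partial\Lambda$ is contained in $V$ or disjoint from $V$, so $\Lambda$ contributes $1$ on each side. The remaining case is symmetric.
\end{proof}

For $a\in E$, let $a^\infty\in\partial T$ be the end of the ray from $o$ labeled $aaa\cdots$.

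\begin{proposition}\label{p:axis}
If a cut $U$ contains exactly one of $a^\infty$ and $\bar a^\infty$, then $c(U)\ge|a|$.
\end{proposition}

\begin{proof}
We induct on the size of a subtree $L$ supporting $U$. If $L=\{o\}$, then $U=U_o(A)$, where $A$ contains exactly one of $a$ and $\bar a$. The claim follows from \pref{e:local} and minimality.

Otherwise, let $u\ne o$ be a leaf of $L$ and let $x$ be the label of the last edge of the path from $o$ to $u$. The set of ends beyond this edge is $V=U_u(E-\{\bar x\})$, and $c(V)=|x|$. After replacing $U$ by its complement if necessary, $U$ contains $U_u(\{x\})$. Then $U\cap V=U_u(A)$ with $x\in A$ and $\bar x\notin A$. Minimality gives $c(U\cap V)\ge c(V)$, so Lemma~\ref{l:submodular} gives
$$c(U\cup V)\le c(U).$$
The cut $U\cup V$ is supported by the subtree obtained from $L$ by deleting the leaf $u$. If one of $a^\infty,\bar a^\infty$ lies in $V$, then its ray is labeled $xxx\cdots$, so it already lies in $U$. Hence $U\cup V$ also contains exactly one of these two ends, and the inductive hypothesis applies to it.
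\end{proof}

\section{Null Cycles}\label{s:cycles}

A {\it null cycle} over a finite cover $R'$ is a non-zero mod~$2$ cycle $z$ in $\Gamma'$ that contains an even number of edges of $\Gamma'_e$ for every edge $e$ of $R'$.

\begin{proposition}\label{p:cycle}
\begin{enumerate}
\item\label{item:one} If $|a|\le1$ for all $a\in E$, then $\vec K$ is a free factor system.
\item\label{item:two} If $|a|\ge2$ for some $a\in E$, then there is a null cycle over some finite cover of $R$.
\end{enumerate}
\end{proposition}

We first work in the universal cover. Let $\mathcal Z$ be the $\Z/2$-vector space of all sets $z$ of edges of $\Gamma_T$, finite or infinite, that contain an even number of edges at each vertex of $\Gamma_T$ and an even number of edges over each edge of $T$. The group $\f$ acts on $\mathcal Z$. The next lemma is closely related to the relative form of the Stallings--Swan theorem; compare \cite[Chapter~IV]{dd}.

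\begin{lemma}\label{l:infinite}
If $|a|\ge2$ for some $a\in E$, then $\mathcal Z\ne0$.
\end{lemma}

\begin{proof}
In the space of finite sets of edges of $\Gamma_T$, consider the subspace spanned by the stars of vertices and by the preimages of edges of $T$. Its annihilator is $\mathcal Z$. Suppose that $\mathcal Z=0$, so that this subspace is everything.

Let $k=|a|$. Let $\epsilon_1,\dots,\epsilon_k$ be the edges of $\Gamma_T$ over the edge of $T$ that leaves $o$ with label $a$, and let $\Lambda_j$ be the sheet containing $\epsilon_j$. These are exactly the sheets split by $V=U_o(\{a\})$. For each $j$ we can write
$$\{\epsilon_j\}=\delta P_j+(\text{the preimage of }Q_j),$$
where $P_j$ is a finite set of vertices of $\Gamma_T$, $Q_j$ is a finite set of edges of $T$, and $\delta$ is the coboundary. Since $T$ is a tree, $Q_j=\delta\phi_j$ for a $\Z/2$-valued function $\phi_j$ on the vertices of $T$. This function is eventually constant along each ray, and the ends at which it is $1$ form a cut $U_j$.

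On a sheet other than $\Lambda_j$, the function $\phi_j$ is constant away from the finite set $P_j$. So $U_j$ does not split that sheet. On $\Lambda_j$ it agrees away from $P_j$ with the characteristic function of one side of $\epsilon_j$. So on $\partial\Lambda_j$ the cut $U_j$ agrees with $V$ or with its complement. It follows that
$$U_0:=V+U_1+\dots+U_k$$
splits no sheet. Thus $c(U_j)\le1<|a|$ for $0\le j\le k$. By Proposition~\ref{p:axis}, each $U_j$ contains both or neither of $a^\infty$ and $\bar a^\infty$. The same must hold for $V=U_0+\dots+U_k$, which is false.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cycle}]
\pref{item:one}: Here $R$ is obtained from $\Gamma$ by identifying all vertices and adding loops. Up to homotopy, vertices can be identified by attaching arcs. So the $K_i$ are carried by disjoint subgraphs of a graph with fundamental group $\f$, and $\vec K$ is a free factor system.

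\pref{item:two}: Restrict the elements of $\mathcal Z$ to the edges of $\Gamma_T$ lying over the $2n$ edges at $o$. The restrictions form a finite vector space $W$. An element $w\in W$ is a tuple $(p_x(w))_{x\in E}$, where $p_x(w)\subset\Gamma_x$ has even cardinality. By Lemma~\ref{l:infinite} and $\f$-invariance, $W\ne0$.

The edges leaving $o$ with labels $x$ and $\bar x$ are in one $\f$-orbit of unoriented edges. Hence the linear maps $p_x$ and $p_{\bar x}$ have the same image. Their fibers over a given point therefore have the same size, and there is a permutation $s_x$ of $W$ with $p_{\bar x}\circ s_x=p_x$. Choose these so that $s_{\bar x}=s_x^{-1}$.

Let $R'$ be the cover with vertex set $W$ in which the edge labeled $x$ from $w$ ends at $s_x(w)$. Over this edge, let $z$ consist of $p_x(w)$. This does not depend on the orientation of the edge. Over the star of the vertex $w$, the chain $z$ is a copy of $w$, so it has even valence at every vertex of $\Gamma'$. Since $W\ne0$, it is a null cycle.
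\end{proof}

The last step is an instance of the familiar construction of periodic points over a free group from balanced local weights; compare \cite{piantadosi}.

\section{Band Systems}\label{s:bands}

In this section we encode surfaces over all finite covers of $R$ by finitely many kinds of local data. For a finite set $X$, let $C_j(X)$ be the space of mod~$2$ simplicial $j$-chains of the full simplex with vertex set $X$. So an element of $C_1(X)$ is a set of pairs in $X$, and an element of $C_2(X)$ is a set of triples. A simplex written with a repeated vertex is understood to be $0$. This convention is compatible with the boundary map.

\begin{definition}\label{d:band}
A {\it band system} $\beta$ over a finite cover $R'$ consists of a chain $\rho_e\in C_1(\Gamma'_e)$ for each edge $e$ of $R'$ and a chain $\tau_v\in C_2(\Gamma'_v)$ for each vertex $v$, such that
\begin{equation}\label{e:band}
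\partial\tau_v=\sum_h\iota_h(\rho_{e(h)})
\end{equation}
for all $v$. Here $h$ runs over the $2n$ half-edges at $v$, and $e(h)$ is the edge containing $h$. The {\it area} of $\beta$ is the total number of triples in the $\tau_v$. Each $\partial\rho_e$ is a subset of $\Gamma'_e$, so
$$\partial\beta:=\sum_e\partial\rho_e$$
is a $1$-chain in $\Gamma'$.
\end{definition}

\subsection{The Linear Program}

\begin{proposition}\label{p:lp}
Suppose that there is a null cycle over some finite cover of $R$. Then band systems with $\partial\beta\ne0$ exist, and among all of them, over all finite covers, the ratio $\area(\beta)/\|\partial\beta\|$ attains a minimum $\lambda\ge0$. A minimizer can be computed.
\end{proposition}

\begin{proof}
Let $z$ be a null cycle over $R'$. The set $z\cap\Gamma'_e$ has even cardinality, so it equals $\partial\rho_e$ for some $\rho_e$. Since $z$ is a cycle, the right side of \pref{e:band} has zero boundary. A simplex is acyclic, so \pref{e:band} can be solved for $\tau_v$. This gives a band system with $\partial\beta=z$.

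Now let $\beta$ be any band system. Using the identifications of Section~\ref{s:background}, the data at a vertex $v$ and on its half-edges form a tuple
$$\theta=\big(\tau,(\rho_x)_{x\in E}\big),$$
where $\tau$ is a set of triples of pieces, $\rho_x\in C_1(\Gamma_x)$, and \pref{e:band} holds. Call such a tuple a {\it type}. There are finitely many types. If $t_\theta$ is the number of vertices of type $\theta$, then
\begin{equation}\label{e:gluing}
\sum_{\theta\,:\,\rho_x=\rho}t_\theta=\sum_{\theta\,:\,\rho_{\bar x}=\rho}t_\theta
\qquad\text{for all }x\in E\text{ and }\rho\in C_1(\Gamma_x).
\end{equation}
Conversely, every non-zero solution of \pref{e:gluing} in non-negative integers comes from a band system. Indeed, take $t_\theta$ vertices of type $\theta$. For each pair $\{x,\bar x\}$ and each $\rho$, match the half-edges $x$ carrying $\rho$ with the half-edges $\bar x$ carrying $\rho$. The result is a finite cover of $R$ with a band system.

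Both $\area(\beta)$ and $\|\partial\beta\|$ are linear functions of $t$ with non-negative rational coefficients. A vertex of type $\theta$ contributes the cardinality of $\tau$ to the first and $\frac12\sum_x\|\partial\rho_x\|$ to the second. The non-negative real solutions of \pref{e:gluing} on which the second function equals $1$ form a non-empty rational polyhedron. The first function is bounded below on it, so attains its minimum at a rational point, which can be computed. Clearing denominators gives the required band system.
\end{proof}

\subsection{From Band Systems to Surfaces}

\begin{lemma}\label{l:build}
From a band system $\beta$ over $R'$ one can construct a surface $S$ over $R'$ such that:
\begin{enumerate}
\item $[\partial S]=\partial\beta$ and $2\chi^-(S)=\area(\beta)$;
\item every component of $S$ has non-empty boundary and $\chi\le0$;
\item\label{item:annulus} every component $S_0$ with $\chi(S_0)=0$ and $[\partial S_0]\ne0$ is essential.
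\end{enumerate}
\end{lemma}

\begin{proof}
We assemble $S$ from tiles whose sides are alternately {\it free sides} and {\it seams}.
\begin{itemize}
\item For each triple in $\tau_v$, take a hexagon. The map $f$ sends it to $v$, and $b$ sends its three free sides to the three vertices in the triple.
\item For each pair $\{\epsilon,\epsilon'\}$ in $\rho_e$, take a rectangle. The map $b$ sends its two free sides along $\epsilon$ and $\epsilon'$, and $f$ projects the rectangle to $e$, collapsing each seam to an endpoint.
\end{itemize}
A seam is mapped by $f$ to a vertex $v$. Its endpoints are mapped by $b$ to two elements of $\Gamma'_v$, which are distinct because the maps $\iota_h$ are injective. Label the seam by this pair. Equation~\pref{e:band} says that each label occurs an even number of times. Glue the seams with a given label in pairs, matching endpoints that have the same image under $b$. The result is a surface $S$ over $R'$, whose boundary is the union of the free sides, and $[\partial S]=\partial\beta$.

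A component made of $p$ hexagons and $q$ rectangles has Euler characteristic $p+q-(3p+2q)/2=-p/2$. This proves the first two items.

A component $S_0$ as in \pref{item:annulus} is an annulus or M\"obius band made of rectangles only. Since $[\partial S_0]\ne0$, some boundary circle is homotopically non-trivial in $\Gamma'$, and hence in $R'$. Free groups are torsion-free, so $f$ is injective on $\pi_1(S_0)\cong\Z$. The universal cover of $S_0$ is a strip, and each of its two boundary lines contains one free side of any given rectangle. These two sides map to distinct edges of $\Gamma_T$ over one edge of $T$, and so to distinct sheets.
\end{proof}

\subsection{From Surfaces to Band Systems}

The following lemma is a mod~$2$ version, for Stallings graphs, of Culler's normal form for surfaces mapping to a graph \cite{culler}.

\begin{lemma}\label{l:normal}
For every surface $S$ over $R'$ there is a band system $\beta$ over $R'$ with $\partial\beta=[\partial S]$ and $\area(\beta)\le2\chi^-(S)$.
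\end{lemma}

\begin{proof}
Band systems over $R'$ can be added. Under addition, $\partial\beta$ is additive and area is subadditive. So we may assume that $S$ is connected.

Homotope $(f,b)$ so that, on each boundary circle, $b$ is either a cyclically reduced edge loop or constant at a vertex. Then homotope $f$, relative to $\partial S$, to be transverse to the midpoints of the edges of $R'$. The preimage of the midpoints consists of circles, which we ignore, and of $r$ disjoint properly embedded arcs. If $r=0$, then $[\partial S]=0$ and we take $\beta=0$. Assume that $r>0$.

The endpoints of an arc over the midpoint of $e$ are mapped by $b$ to the midpoints of edges $\epsilon,\epsilon'\in\Gamma'_e$, possibly equal. Let $\rho_e$ be the sum of the chains $\{\epsilon,\epsilon'\}$ over all such arcs. Then $\partial\rho_e$ is the set of edges over $e$ that $b$ crosses an odd number of times. Thus $\sum_e\partial\rho_e=[\partial S]$.

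Cut $S$ along the $r$ arcs to get a surface $S^\circ$. Call a boundary circle of $S^\circ$ a {\it polygon} if it contains a copy of an arc. A polygon consists of $k\ge1$ copies of arcs, alternating with $k$ segments of $\partial S$. Each segment is mapped by $b$ from a midpoint to a midpoint through a single vertex. Let $y_1,\dots,y_k$ be these vertices, in cyclic order.

By transversality, the two sides of an arc over $e$ are mapped into the two half-edges of $e$, one into each. So each copy of the arc has an associated half-edge $h$. If the arc has endpoints on $\epsilon$ and $\epsilon'$, then the segments adjacent to this copy pass through $\iota_h(\epsilon)$ and $\iota_h(\epsilon')$. It follows that all the $y_i$ of a polygon lie over one vertex $v$ of $R'$. It also follows that the right side of \pref{e:band} is the sum, over the polygons over $v$, of the chains
\begin{equation}\label{e:polygon}
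\{y_1,y_2\}+\{y_2,y_3\}+\dots+\{y_k,y_1\}.
\end{equation}
Moreover $k\ge2$. For if $k=1$, the one segment enters and leaves $y_1$ over the same half-edge of $R'$. Since $m'$ is an immersion, $b$ would then backtrack.

The chain \pref{e:polygon} is the boundary of $\sum_{i=2}^{k-1}\{y_1,y_i,y_{i+1}\}$, which has at most $k-2$ terms. Let $\tau_v$ be the sum of these $2$-chains over the polygons over $v$. We have now defined a band system $\beta$ with $\partial\beta=[\partial S]$.

Let $p$ be the number of polygons. They contain $2r$ copies of arcs in all, so $\area(\beta)\le2r-2p$. Since $S$ is connected and $r>0$, every component of $S^\circ$ contains a polygon. In particular each has Euler characteristic at most $1$, and
$$p\ge\chi(S^\circ)=\chi(S)+r.$$
Therefore $\area(\beta)\le-2\chi(S)\le2\chi^-(S)$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{s:T2}

\begin{proposition}\label{p:essential}
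If $|a|\ge2$ for some $a\in E$, then one can construct an essential surface over a finite cover of $R$.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:cycle} there is a null cycle. Let $\lambda$ be given by Proposition~\ref{p:lp}. By Lemma~\ref{l:normal}, every surface $S$ over every finite cover of $R$ satisfies
\begin{equation}\label{e:main}
2\chi^-(S)\ge\lambda\,\big\|[\partial S]\big\|.
\end{equation}
Apply Lemma~\ref{l:build} to a minimizing band system $\beta$, and let the $S_j$ be the components of the resulting surface. Then
$$\sum_j2\chi^-(S_j)=\lambda\|\partial\beta\|\le\sum_j\lambda\,\big\|[\partial S_j]\big\|,$$
so every $S_j$ satisfies \pref{e:main} with equality. Let $S$ be a component with $[\partial S]\ne0$. We claim that $S$ is essential. By Lemma~\ref{l:build}\pref{item:annulus} we may assume that $\chi(S)<0$.

The surface $S$ lies over a connected finite cover $R'=T/F'$. Let $S_T=S\times_{R'}T$, a regular cover of $S$ with deck group $F'$. Each component $\hat S$ of $S_T$ is the cover of $S$ corresponding to the kernel of $f_*$. Suppose that $S$ is not essential. Then we can choose a compact set $\gamma\subset\hat S$ in one of two ways.
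\begin{itemize}
\item[(a)] If $f_*$ is not injective, then $\hat S$ is not simply connected. Let $\gamma$ be a homotopically non-trivial simple closed curve in its interior.
\item[(b)] If $f_*$ is injective, then $\hat S=\tilde S$, and two of its boundary components map to the same sheet $\Lambda$. Let $\gamma$ be a properly embedded arc joining them.
\end{itemize}

Only finitely many non-trivial $g\in F'$ satisfy $g\gamma\cap\gamma\ne\emptyset$. By residual finiteness, some subgroup $F''<F'$ of finite index $d$ contains none of them. Then $\gamma$ embeds in $S''=S_T/F''$, which is a surface over $R''=T/F''$.

Now $S''$ is a $d$-fold cover of $S$, and $[\partial S'']$ is the full preimage of $[\partial S]$ in $\Gamma''=R''\times_R\Gamma$. Both sides of \pref{e:main} have been multiplied by $d$, so equality holds for $S''$. We reach a contradiction by decreasing $\chi^-(S'')$ without changing $[\partial S'']$. Let $\chi_1<0$ be the Euler characteristic of the component of $S''$ that contains $\gamma$.

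{\it Case (a).} The curve $\gamma$ is null-homotopic in $R''$, since its image lifts to a loop in $T$. Cut along $\gamma$, cap the one or two new boundary circles with discs, and extend $f$ over these discs. The map $b$ is unchanged.

If $\gamma$ does not separate its component, that component is replaced by a connected surface of Euler characteristic $\chi_1+1$ or $\chi_1+2$. If $\gamma$ separates, the component is replaced by two surfaces whose Euler characteristics sum to $\chi_1+2$. Neither is a sphere, because $\gamma$ does not bound a disc. So either both Euler characteristics are non-positive, or they are $1$ and $\chi_1+1$. In every case $\chi^-$ decreases.

{\it Case (b).} Let $\sigma$ be a path in $\Lambda$ joining the images of the endpoints of $\gamma$. The images of $\gamma$ and $\sigma$ in the tree $T$ are homotopic relative to their endpoints. So we may homotope $f:S''\to R''$, relative to $\partial S''$, until it maps $\gamma$ along the image of $\sigma$. Cut along $\gamma$, and extend $b$ over both copies of $\gamma$ by the image of $\sigma$ in $\Gamma''$. The two copies cancel mod~$2$, so $[\partial S'']$ is unchanged.

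The cut raises the Euler characteristic by one, and it creates no disc. Indeed, if $\gamma$ does not separate, the new component has Euler characteristic $\chi_1+1\le0$. If $\gamma$ separated off a disc, it would be homotopic into $\partial S''$ relative to its endpoints, and its lift to $\hat S$ would have both endpoints on one boundary component. Hence $\chi^-$ decreases in this case too.
\end{proof}

To prove Theorem~\ref{T2}, compute a minimal rose using Lemma~\ref{l:minimal}. If $|a|\le1$ for all $a\in E$, then $\vec K$ is a free factor system by Proposition~\ref{p:cycle}. Otherwise Proposition~\ref{p:essential} constructs an essential surface.

It remains to see that the two alternatives exclude each other. Since $T$ and the sheets are contractible, any essential surface for $\vec K$ is realized by an essential surface over $R$. So this follows from Lemma~\ref{l:double} below, because a free group has no surface subgroup.\qed

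\section{Proof of Theorem~\ref{T1}}\label{s:T1}

\begin{lemma}\label{l:double}
\begin{enumerate}
\item\label{item:isfree} If $\vec K$ is a free factor system, then $D(\f,\vec K)$ is free.
\item\label{item:hassurface} If there is an essential surface over a finite cover of $R$, then $D(\f,\vec K)$ has a surface subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
\pref{item:isfree}: Represent the $K_i$ by disjoint subgraphs of a graph with fundamental group $\f$. Gluing two copies of this graph along these subgraphs gives a graph with fundamental group $D(\f,\vec K)$.

\pref{item:hassurface}: Composing with the covering maps, we may regard the essential surface $S$ as a surface over $R$. Let $X$ be obtained from $\Gamma\times[0,1]$ by attaching each end to its own copy of $R$ using $m$. Then $\pi_1(X)=D(\f,\vec K)$. Let $\Sigma$ be obtained from $\partial S\times[0,1]$ by attaching each end to its own copy of $S$. This is a closed connected surface with $\chi(\Sigma)=2\chi(S)\le0$.

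The maps $f$ and $b$ define a map of graphs of spaces $\Sigma\to X$, and hence an equivariant map of Bass--Serre trees. The edges at a vertex of the first tree correspond to the boundary components of $\tilde S$. The edges at a vertex of the second correspond to the sheets. Since $S$ is essential, the map of trees is locally injective, and therefore injective.

An element of the kernel of $\pi_1(\Sigma)\to\pi_1(X)$ thus fixes every vertex of the first tree. It lies in a copy of $\pi_1(S)$, and so it is trivial because $f_*$ is injective. Either $\Sigma$ or its orientation cover provides the surface subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Propositions~\ref{p:cycle} and~\ref{p:essential} and Lemma~\ref{l:double}, the group $D(\f,\vec K)$ is free if $\vec K$ is a free factor system, and has a surface subgroup otherwise. This proves \pref{item:free}.

For \pref{item:vf}, let $B$ be the disjoint union of classifying spaces for the $K_i$, and let $M\supset B$ be the mapping cylinder of the natural map from $B$ to a classifying space for $G$. Then $D(G,\vec K)=\pi_1(M\cup_BM)$. Let $M'\to M$ be the cover corresponding to a free subgroup $F<G$ of finite index, and let $B'$ be the preimage of $B$. Then $M'\cup_{B'}M'$ is a finite cover of $M\cup_BM$. Its fundamental group is $D(F,\vec K')$, where $\vec K'$ lists the fundamental groups of the components of $B'$. These are finite in number and finitely generated. By the previous paragraph, $D(F,\vec K')$ is free or has a surface subgroup.

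Finally, a one-ended group is not virtually free, and a hyperbolic group does not contain $\Z^2$.
\end{proof}

\section{Detecting Free Factors}\label{s:application}

Here $N=1$, and $\Gamma\to R$ is the Stallings graph of $K=K_1$. Fix a basis of $\f$, so that $U(d)^n$ is identified with the space of homomorphisms $\f\to U(d)$. Section~\ref{s:cycles} shows that free factors are detected by the mod~$2$ homology of finite covers. Essential surfaces let us pass to characteristic zero.

\begin{theorem}\label{t:detect}
Let $w_1,\dots,w_k$ be a basis of a non-trivial subgroup $K<\f$. The following are equivalent.
\begin{enumerate}
\item\label{item:ff} $K$ is a free factor of $\f$.
\item\label{item:sub} The word map $(w_1,\dots,w_k):U(d)^n\to U(d)^k$ is a submersion for every $d$.
\item\label{item:hom} The map $H_1(\Gamma';\Q)\to H_1(R';\Q)$ is injective for every finite cover $R'\to R$.
\end{enumerate}
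\end{theorem}

\begin{proof}
\pref{item:ff}$\implies$\pref{item:sub}: Extend $w_1,\dots,w_k$ to a basis of $\f$. The change of basis is a diffeomorphism of $U(d)^n$, after which the word map is a coordinate projection.

\pref{item:sub}$\implies$\pref{item:hom}: Let $\Omega$ be the vertex set of $R'$, of cardinality $d$, and let $\pi:\f\to U(d)$ be the associated permutation representation. The group $\f$ acts on the Lie algebra $\mathfrak u(d)$ by conjugation through $\pi$. After trivializing tangent bundles by right translation, the derivative of the word map at $\pi$ is the restriction map on cocycles
$$Z^1(\f;\mathfrak u(d))\to Z^1(K;\mathfrak u(d)).$$
By hypothesis it is onto. The diagonal matrices form a direct summand of the module $\mathfrak u(d)$, isomorphic to $\R^\Omega$. So $H^1(\f;\R^\Omega)\to H^1(K;\R^\Omega)$ is onto. This is the map $H^1(R';\R)\to H^1(\Gamma';\R)$, and \pref{item:hom} follows by duality.

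\pref{item:hom}$\implies$\pref{item:ff}: Suppose that $K$ is not a free factor, and let $S$ be an essential surface over $R$. Connected finite covers of $S$ are essential, so we may take $S$ to be oriented. Let $P=f_*\pi_1(S)$, and lift $(f,b)$ to $(T/P,\Gamma_T/P)$.

The map from boundary components of $\tilde S$ to sheets is injective and $P$-equivariant. Hence distinct boundary circles of $S$ go to distinct components of $\Gamma_T/P$, and each induces an isomorphism on fundamental groups. So $\partial S$ defines a non-zero integral $1$-cycle in $\Gamma_T/P$.

By M.~Hall's theorem \cite{hall}, in the form given in \cite{stallings}, the cover $T/P\to R$ factors through a finite cover $R'$ in which a given finite subgraph containing the image of $S$ embeds. The part of $\Gamma_T/P$ over this subgraph then embeds in $\Gamma'$. So $\partial S$ defines a non-zero element of $H_1(\Gamma';\Q)$. Its image in $H_1(R';\Q)$ is zero because it bounds $S$.
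\end{proof}

\begin{thebibliography}{99}

\bibitem{questions} M.~Bestvina, \emph{Questions in geometric group theory}, problem list, updated 2004.

\bibitem{bfh} M.~Bestvina, M.~Feighn and M.~Handel, \emph{A McCool Whitehead type theorem for finitely generated subgroups of $\mathsf{Out}(F_n)$}, arXiv:2009.10052.

\bibitem{cal:homology} D.~Calegari, \emph{Surface subgroups from homology}, Geom. Topol. \textbf{12} (2008), 1995--2007.

\bibitem{cal:rational} D.~Calegari, \emph{Stable commutator length is rational in free groups}, J. Amer. Math. Soc. \textbf{22} (2009), 941--961.

\bibitem{cw} D.~Calegari and A.~Walker, \emph{Surface subgroups from linear programming}, Duke Math. J. \textbf{164} (2015), 933--972.

\bibitem{cwilton} D.~Calegari and H.~Wilton, \emph{Random graphs of free groups contain surface subgroups}, preprint, 2013.

\bibitem{culler} M.~Culler, \emph{Using surfaces to solve equations in free groups}, Topology \textbf{20} (1981), 133--145.

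\bibitem{dd} W.~Dicks and M.~J. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

\bibitem{gersten} S.~M. Gersten, \emph{On Whitehead's algorithm}, Bull. Amer. Math. Soc. \textbf{10} (1984), 281--284.

\bibitem{gw} C.~Gordon and H.~Wilton, \emph{On surface subgroups of doubles of free groups}, J. Lond. Math. Soc. \textbf{82} (2010), 17--31.

\bibitem{hall} M.~Hall, Jr., \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. \textbf{67} (1949), 421--432.

\bibitem{ko} S.-h. Kim and S.-i. Oum, \emph{Hyperbolic surface subgroups of one-ended doubles of free groups}, J. Topol. \textbf{7} (2014), 927--947.

\bibitem{kw} S.-h. Kim and H.~Wilton, \emph{Polygonal words in free groups}, Q. J. Math. \textbf{63} (2012), 399--421.

\bibitem{piantadosi} S.~Piantadosi, \emph{Symbolic dynamics on free groups}, Discrete Contin. Dyn. Syst. \textbf{20} (2008), 725--738.

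\bibitem{pp} D.~Puder and O.~Parzanchevski, \emph{Measure preserving words are primitive}, J. Amer. Math. Soc. \textbf{28} (2015), 63--97.

\bibitem{stallings} J.~R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem{whitehead} J.~H.~C. Whitehead, \emph{On equivalent sets of elements in a free group}, Ann. of Math. \textbf{37} (1936), 782--800.

\bibitem{wilton} H.~Wilton, \emph{Essential surfaces in graph pairs}, J. Amer. Math. Soc. \textbf{31} (2018), 893--919.

\bibitem{wilton:cubulated} H.~Wilton, \emph{Surface groups among cubulated hyperbolic and one-relator groups}, preprint, 2024.

\end{thebibliography}

\end{document}
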